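\documentclass{amsart}
\usepackage{amssymb}
\usepackage{euscript}
\numberwithin{equation}{section}
\renewcommand{\subsection}[1]{\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}
\newcommand{\mybox}[1]{\parbox[t]{0.86\textwidth}{#1}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\scrO}{\EuScript O}
\newcommand{\Ku}{\mathit{Ku}}
\newcommand{\Hom}{\mathit{Hom}}
\newcommand{\Ext}{\mathit{Ext}}
\newcommand{\Tor}{\mathit{Tor}}
\newcommand{\Sym}{\mathit{Sym}}
\newcommand{\Der}{\mathit{Der}}
\newcommand{\id}{\mathit{id}}
\newcommand{\sO}{\mathsf O}
\newcommand{\sS}{\mathsf S}
\newcommand{\iso}{\cong}

\title[The categorical Torelli problem]{Anticanonical linear systems on Kuznetsov components and the categorical Torelli problem}
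\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Fano manifold of dimension at least three, of Picard rank one and index one, is determined by its Kuznetsov component, provided that its anticanonical ring is generated in degree one. We prove the same for every smooth Fano complete intersection whose index is at most a third of its dimension, and for most complete intersections of hypersurfaces of equal degree, in any index. The manifold is recovered from the natural transformations from the Serre functor to the identity.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether a Fano manifold can be recovered from the main piece of its derived category. We show that it can, for large classes of manifolds and without genericity assumptions. The method is to regard that piece as a noncommutative variety, and to study its anticanonical linear system.

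\subsection{Kuznetsov components}
Let $X$ be a complex Fano manifold of dimension $n$ and index $i$, whose Picard group is generated by an ample line bundle $\scrO(1)$. Thus $\omega_X \iso \scrO(-i)$. The bounded derived category $D(X)$ determines $X$ \cite{BO}. The Kuznetsov component is the smaller category
\begin{equation}
\Ku(X) = \{F \in D(X) : R\Hom(\scrO(j),F) = 0 \text{ for } j = 0,\dots,i-1\}.
\end{equation}
The \emph{categorical Torelli problem} asks when $\Ku(X)$ still determines $X$; see \cite{PS} for a survey. Tensoring with $\scrO(1)$ and projecting back gives an autoequivalence $\sO$ of $\Ku(X)$, the rotation functor \cite{Kcy}. In the weaker, \emph{polarised} form of the problem, one is given $\sO$ as well. Throughout, equivalences are understood to be of Fourier--Mukai type.

The first positive answer concerned cubic threefolds \cite{BMMS}. Huybrechts and Rennemo \cite{HR} treated the polarised problem for a class of hypersurfaces, by finding the Jacobian ring inside the natural transformations from the identity to powers of $\sO$. Pirozhkov \cite{Pir} extended this, and Lin, Rennemo and Zhang \cite{LZ,LRZ} removed the polarisation for most hypersurfaces. There are also results on cyclic covers \cite{DJR} and on threefolds of genus at least six \cite{JLZ}. Intersections of quadrics can be studied through Clifford algebras \cite{Kq}.

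The results known to us thus depend on a single defining equation, on quadrics, or on the geometry of particular low-dimensional families. The threefold of type $(2,3)$ in $\bP^5$ illustrates the difficulty. Its Kuznetsov component is not fractional Calabi--Yau, and has no Serre-invariant stability condition \cite{KP}. As far as we know, the problem was open already in that case.

\subsection{Noncommutative linear systems}
Our approach comes from Seidel's work on Lefschetz pencils \cite{Sei}. There, two natural transformations from the Serre functor of a Fukaya category to the identity are treated as sections spanning a noncommutative pencil. They retain geometric information, such as the fibre, which is not apparent from the objects and morphisms. More generally, \cite[Section 2c]{Sei} considers linear systems whose sections are maps from a bimodule to the diagonal, possibly of nonzero degree.

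We apply this idea to $\Ku(X)$, using only the sections and not the higher operations of \cite{Sei}. There are two linear systems to consider. The first is the anticanonical one. If $\sS$ is the Serre functor of $\Ku(X)$ and $2i<n$, we find that
\begin{equation} \label{eq:anticanonical}
\Hom^n(\sS,\id) \iso H^0(X,\omega_X^{-1}).
\end{equation}
In a range of degrees, the relations between these sections are the equations of $X$. The second linear system exists when $X$ is the base locus of a pencil, or larger linear system, of hypersurfaces. It has one section for each equation, and allows us to extract roots of $\sS$.

\subsection{Results}
We start with the case where $\Ku(X)$ is the orthogonal complement of $\scrO_X$.

\begin{thm} \label{th:prime}
Let $X$ and $X'$ be Fano manifolds of dimension at least three. Suppose that their Picard groups are generated by the canonical class, and that their anticanonical rings are generated in degree one. If $\Ku(X)$ and $\Ku(X')$ are equivalent, then $X \iso X'$.
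\end{thm}

This applies to every prime Fano threefold with very ample anticanonical bundle. The proof uses no classification of Fano manifolds.

\begin{thm} \label{th:ci}
Let $X$ and $X'$ be smooth Fano complete intersections in projective space, of the same dimension $n$ and index $i$, with equivalent Kuznetsov components. Then $X \iso X'$ in each of the following situations.
\begin{itemize}
\item[(a)] $3i \leq n$.
\item[(b)] Both are cut out by $k \geq 2$ equations of degree $d \geq 3$. If $k=2$ or $k=d=3$, we also assume that $d$ does not divide $i$.
\end{itemize}
\end{thm}

Multidegrees of given dimension and index correspond to partitions of $n+1-i$. Hence the proportion of families of $n$-dimensional Fano complete intersections covered by (a) tends to $1$ as $n \to \infty$. For the polarised problem, much less has to be assumed about the index.

\begin{thm} \label{th:polarised}
Let $X$ and $X'$ be Fano manifolds of Picard rank one, with the same dimension $n$ and index $i \leq n-2$. Suppose that the section rings of $\scrO(1)$ are generated in degree one. If there is an equivalence $\Ku(X) \to \Ku(X')$ which commutes with the rotation functors, then $X \iso X'$.
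\end{thm}

\begin{remark}
Some hypotheses are needed. There are non-isomorphic cubic fourfolds with equivalent Kuznetsov components \cite{HR,PS}. For threefolds of genus eight, Theorem \ref{th:prime} fails if one removes a second exceptional bundle \cite{K14}. We do not claim that the hypotheses of Theorem \ref{th:ci} are optimal. In particular, we do not settle the unpolarised problem for unequal degrees when $3i>n$.
\end{remark}

\begin{remark}
Recovering a variety from natural transformations involving its Serre functor goes back to \cite{BO}. For Kuznetsov components of hypersurfaces, it is the method of \cite{HR,LZ,LRZ}. Our basic degree estimate is a twisted version of Kuznetsov's height estimate for Hochschild cohomology \cite{Kh}. The passage from a Jacobian ideal to an equation adapts Donagi's argument \cite{Don}.
\end{remark}

\subsection{Content of the paper}
Section \ref{sec:basic} fixes notation. Section \ref{sec:sections} computes sections of the powers of $\sO$, and the relations between them. Section \ref{sec:reconstruction} recovers $X$ from that information, proving Theorems \ref{th:prime}, \ref{th:ci}(a) and \ref{th:polarised}. Section \ref{sec:equations} introduces the second linear system and proves Theorem \ref{th:ci}(b). Section \ref{sec:example} contains an example.

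\section{Basic notions\label{sec:basic}}

\subsection{Functors}
All categories carry their natural dg enhancements, and functors are dg quasi-functors. We write $\Hom^s(T,T')$ for the natural transformations of degree $s$, taken in the homotopy category of such functors. For endofunctors of $D(X)$, that category is $D(X \times X)$ \cite{Toen}, and we do not distinguish a functor from its kernel. The kernel $F \boxtimes G$ acts by $N \mapsto F \otimes R\Gamma(G \otimes N)$.

To an autoequivalence $T$ one associates the graded algebra
\begin{equation}
\Gamma(T) = \bigoplus_{m \geq 0} \Hom^0(\id,T^m),
\end{equation}
in which the product of $\alpha \in \Gamma(T)_m$ and $\alpha'$ is $T^m(\alpha') \circ \alpha$. An equivalence which intertwines $T$ and $T'$, up to isomorphism, induces $\Gamma(T) \iso \Gamma(T')$. Any equivalence intertwines Serre functors.

\subsection{The rotation functor}
Write
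\[
A = \bigoplus_{m \geq 0} H^0(X,\scrO(m)).
\]
By Kodaira vanishing, $\scrO(m)$ has no higher cohomology for $m>-i$, and no intermediate cohomology for any $m$. In particular $A$ is Gorenstein, with canonical module $A(-i)$.

Let $\tau$ be tensor product with $\scrO(1)$. Let $L_j$ be left mutation through $\scrO(j)$, which is the cone of $\scrO(j) \boxtimes \scrO(-j) \to \scrO_\Delta$. Then $\tau L_j \iso L_{j+1}\tau$. The left adjoint to the inclusion of $\Ku(X)$ is $\pi = L_0 \cdots L_{i-1}$. The functor $L_0\tau$ preserves $\Ku(X)$, and $\sO$ is its restriction. For $M \geq 0$ we therefore have, as endofunctors of $D(X)$,
\begin{equation} \label{eq:powers}
\sO^M \pi \iso L_0 L_1 \cdots L_{M+i-1}\, \tau^M.
\end{equation}
By adjunction, the inverse Serre functor of $\Ku(X)$ is the composite of that of $D(X)$ with $\pi$. This means that
\begin{equation} \label{eq:serre}
\sS^{-1} \iso \pi\tau^i[-n] \iso \sO^i[-n].
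\end{equation}
In particular, $\sO$ is invertible. Adjunction also shows that
\begin{equation} \label{eq:adjunction}
\Hom^s(\id,T) \iso \Ext^s_{X \times X}(\scrO_\Delta, T\pi)
\end{equation}
for any endofunctor $T$ of $\Ku(X)$. Hence natural transformations between two endofunctors, one of which is invertible, form a space of finite total dimension.

\subsection{Sections}
An element of $A_M$ is a natural transformation $\id \to \tau^M$. Compose it with the natural map $\tau^M \to (L_0\tau)^M$, and restrict to $\Ku(X)$. The outcome is a map
\begin{equation}
\phi_M: A_M \longrightarrow \Hom^0(\id,\sO^M).
\end{equation}
By naturality, the $\phi_M$ form an algebra homomorphism $A \to \Gamma(\sO)$. In terms of \eqref{eq:adjunction}, $\phi_M$ is induced by the natural map from $\tau^M = \scrO_\Delta(M)$ to \eqref{eq:powers}.

\section{Sections of the rotation functor\label{sec:sections}}

In this section we fix $M \geq 0$, and set $\ell = M+i$.

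\subsection{The bar complex}
Carrying out the mutations in \eqref{eq:powers} one at a time gives an exact triangle
\begin{equation} \label{eq:triangle}
B \longrightarrow \scrO_\Delta(M) \longrightarrow \sO^M\pi.
\end{equation}
Here $B$ is the complex of vector bundles whose term in degree $-p$ is
\begin{equation}
B_p = \bigoplus_{0 \leq j_0 < \cdots < j_p < \ell} A_{j_1-j_0} \otimes \cdots \otimes A_{j_p-j_{p-1}} \otimes \big(\scrO(j_0) \boxtimes \scrO(M-j_p)\big).
\end{equation}
The differential is the bar differential, and $B_0 \to \scrO_\Delta(M)$ is restriction to the diagonal. No other terms occur, because $R\Hom(\scrO(j),\scrO(j'))$ is concentrated in degree zero for $j<j'$.

Grothendieck duality for the diagonal embedding says that
\begin{equation} \label{eq:duality}
\Ext^s_{X \times X}(\scrO_\Delta,G) \iso H^{s-n}(X, L\Delta^*G \otimes \scrO(i)).
\end{equation}
The bundle $\Delta^*B_p \otimes \scrO(i)$ is a sum of copies of the $\scrO(\ell+j_0-j_p)$. These have positive degree, hence no higher cohomology. It follows that
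\begin{equation} \label{eq:q}
\Ext^s(\scrO_\Delta,B) \iso H_{n-s}(Q), \qquad Q_p = H^0(X,\Delta^*B_p \otimes \scrO(i)).
\end{equation}
The complex $Q$ has the following description.
\begin{equation} \label{eq:circle}
\mybox{Think of $\bZ/\ell$ as a subset of a circle of length $\ell$. The points $j_0<\cdots<j_p$ cut the circle into $p+1$ arcs. The corresponding summand of $Q_p$ is the tensor product of the spaces $A_m$, with $m$ running over the lengths of those arcs. The differential removes the point $j_b$, with sign $(-1)^b$, and multiplies the factors on the two arcs which meet there.}
\end{equation}
We write elements of $Q_p$ as sums of terms $a_0 \otimes \cdots \otimes a_p$. Here $a_b$ belongs to the arc ending at $j_b$, so that $a_0$ belongs to the arc passing from $\ell-1$ to $0$.

\begin{lemma} \label{th:estimate}
The map $\phi_M$ is bijective for $M<n-i$, and injective for $M \leq n-i$. Moreover, $\Hom^s(\id,\sO^M) = 0$ for $s < \min(0,n-i-M)$.
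\end{lemma}

\begin{proof}
We have $Q_p = 0$ for $p \geq \ell$, so \eqref{eq:q} vanishes for $s \leq n-\ell$. By \eqref{eq:adjunction} and \eqref{eq:triangle}, the map
\[
\Ext^s(\scrO_\Delta,\scrO_\Delta(M)) \longrightarrow \Hom^s(\id,\sO^M)
\]
is bijective for $s<n-\ell$, and injective for $s = n-\ell$. Its source is zero for $s<0$, and is $A_M$ for $s=0$.
\end{proof}

Taking $M=i$ and using \eqref{eq:serre} gives \eqref{eq:anticanonical}. It also shows the following, provided that $A_i \neq 0$.
\begin{equation} \label{eq:dimension}
\mybox{If $2i<n$, the dimension $n$ is the lowest degree in which there is a nonzero natural transformation from $\sS$ to the identity.}
\end{equation}

\subsection{The Jacobian ideal}
Beyond the range of Lemma \ref{th:estimate}, the map $\phi_M$ acquires a kernel, which we now determine. Let $Y \to X$ be the $\bC^*$-bundle on which the elements of $A$ are functions, and $E$ its Euler vector field. Then $A_M = H^0(X,\Omega^n_X(\ell))$ is the space of $n$-forms on $Y$ which have weight $\ell$ and are annihilated by $\iota_E$.

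\begin{lemma} \label{th:jacobian}
The kernel of $\phi_M$ is spanned by the forms $\iota_E(da_0 \wedge \cdots \wedge da_n)$, where the $a_b \in A$ are homogeneous of positive degree, and their degrees add up to $\ell$.
\end{lemma}

\begin{proof}
By \eqref{eq:triangle}--\eqref{eq:q}, the kernel is the image of the map
\[
\delta: H_n(Q) \longrightarrow H^0\big(X, L_n\Delta^*\scrO_\Delta \otimes \scrO(\ell)\big) = H^0(X,\Omega^n_X(\ell)).
\]
This can be computed locally. Let $\sigma$ trivialise $\scrO(1)$ over an affine open subset $U$, and write $\bar a = a/\sigma^{\deg a}$. The assignment $a \mapsto \bar a$ defines a chain map from $B|(U \times U)$ to the bar resolution of $\scrO(U)$, compatible with the augmentations. Now restrict to the diagonal and use the Hochschild--Kostant--Rosenberg isomorphism. Up to a nonzero constant, the image of a cycle $z = \sum a_0 \otimes \cdots \otimes a_n$ is
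\[
\delta(z)|U = \sum \bar a_0\, d\bar a_1 \wedge \cdots \wedge d\bar a_n \cdot \sigma^\ell.
\]
In other words, $\delta(z)$ and $\eta = \sum a_0\, da_1 \wedge \cdots \wedge da_n$ have the same restriction to the hypersurface $\{\sigma = 1\} \subset Y$. Every tangent hyperplane of $Y$ transverse to $E$ is tangent to such a hypersurface, and these hyperplanes are dense. Hence $\delta(z) = \eta$. In particular $\iota_E\eta = 0$, and Cartan's formula gives $\ell\eta = \iota_E\, d\eta$. This proves one inclusion.

Conversely, fix $a_0,\dots,a_n$ as in the statement. Consider all tilings of the circle by arcs with endpoints in $\bZ/\ell$, labelled by $b = 0,\dots,n$, where arc $b$ has length $\deg a_b$. Placing $a_b$ on arc $b$ gives an element of $Q_n$. Multiply it by the sign of the permutation which puts the starting points of the arcs $0,\dots,n$ into increasing order. Let $z$ be the sum over all tilings.

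A term of $\partial z$ comes from a tiling together with two consecutive arcs. Exchanging those arcs gives the same term with the opposite sign, because $A$ is commutative. So $z$ is a cycle. There are $n!\deg a_b$ tilings in which arc $b$ is the one passing from $\ell-1$ to $0$, and they all make the same contribution to $\delta(z)$. Therefore
\[
\delta(z) = \pm n! \sum_b (-1)^b \deg(a_b)\, a_b\, da_0 \wedge \cdots \widehat{da_b} \cdots \wedge da_n,
\]
which is $\pm n!\, \iota_E(da_0 \wedge \cdots \wedge da_n)$.
\end{proof}

If $A$ is generated in degree one, the forms in Lemma \ref{th:jacobian} span the degree $M$ part of the ideal generated by those in which all $a_b$ are coordinates. The adjunction formula then gives:
\begin{equation} \label{eq:minors}
\mybox{If $X$ is a complete intersection, the kernel of $A \to \Gamma(\sO)$ is generated by the maximal minors of the Jacobian matrix of its equations.}
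\end{equation}
For hypersurfaces, this is the Jacobian ideal that appears in \cite{HR}.

\section{Reconstruction\label{sec:reconstruction}}

From now on $A$ is generated by $V = A_1$, and $R = \Sym(V)$. We write $x_a$ for a basis of $V$.

\subsection{Complete intersections}
The equations of a complete intersection have degrees $d_j \geq 2$, with
\begin{equation} \label{eq:degrees}
\textstyle \sum_j (d_j-1) = n+1-i.
\end{equation}

\begin{prop} \label{th:main}
Let $X$ and $X'$ be smooth Fano complete intersections of dimension $n$ and index $i$. Let $q \geq 1$ satisfy $2q+i \leq n$. If there is an equivalence $\Ku(X) \to \Ku(X')$ which commutes with $\sO^q$, then $X \iso X'$.
\end{prop}

\begin{proof}
\emph{Step 1: equations of low degree.} Let $Z \supset X$ be the complete intersection defined by those equations which have degree at most $2q$. It may be singular, or be the whole projective space. Let $C$ be its homogeneous coordinate ring.

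By Lemma \ref{th:estimate}, the degree one part of $\Gamma(\sO^q)$ is $A_q = C_q$. The quadratic relations between its elements are the kernel of $\Sym^2(C_q) \to A_{2q} = C_{2q}$. These quadrics cut out the scheme $Z$, embedded by $\scrO(q)$. Indeed, the $q$-th Veronese subring of $R$ is quadratic, and that of $C$ is its quotient by elements of degrees $q$ and $2q$.

Our equivalence therefore gives an isomorphism $Z \iso Z'$ which preserves $\scrO(q)$. The Picard group of a complete intersection of dimension at least three is freely generated by $\scrO(1)$, with no smoothness assumption \cite[Exp.\ XII, Cor.\ 3.7]{SGA2}. So the isomorphism preserves $\scrO(1)$. We may thus identify $C$ with $C'$, in a way which in degree $q$ agrees with the identification given by the equivalence. Then:
\begin{equation} \label{eq:same}
\mybox{For every multiple $M$ of $q$, the kernel $J_M$ of $C_M \to A_M \to \Hom^0(\id,\sO^M)$ is the same for $X$ and $X'$.}
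\end{equation}
If $\dim Z = n$, we have $X = Z = X'$.

Suppose next that $\dim Z \geq n+2$. Then $X$ and $X'$ each have at least two equations of degree at least $2q+1$. By \eqref{eq:degrees}, all their equations have degree at most $n+2-i-2q$. The interval $[n+2-i-2q,\,n-i]$ contains a multiple $M$ of $q$. By Lemma \ref{th:estimate}, $J_M$ is then the space of degree $M$ equations of $X$ in $Z$, and these cut out $X$. The same holds for $X'$, so $X = X'$.

In the remaining case, $X$ and $X'$ are cut out in $Z$ by single equations $f$ and $f'$. By \eqref{eq:degrees}, these have the same degree $d \geq 2q+1$. Let $M$ be the multiple of $q$ which lies in $[d,\,d+q-1]$.

\emph{Step 2: derivations.} Let $g \in C_d$ be any element which defines a smooth $n$-dimensional subscheme $X_g \subset Z$. We claim:
\begin{equation} \label{eq:derivations}
\mybox{Let $D$ be a homogeneous derivation of $C$ of degree $j$, where either $j=0$, or $0 \leq j \leq q$ and $q \geq 2$. If $Dg = 0$, then $D = 0$.}
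\end{equation}
The derivation descends to $C/(g)$, and defines a section of $T_{X_g}(j) = \Omega^{n-1}_{X_g}(j+i)$. On a smooth complete intersection of dimension $n$, one has $H^0(\Omega^{n-1}(t)) = 0$ for $t<n-1$ \cite[Satz 8.11]{Fle}. Our assumptions give $j+i \leq n-2$, so the section vanishes. Hence $D \equiv hE$ modulo $g$, for some $h \in C_j$. Since $j+1<d$, the equality $Dx_a = hx_a$ holds in $C$ itself. Then $0 = Dg = dhg$, and so $h=0$. This proves \eqref{eq:derivations}. From it we deduce:
\begin{equation} \label{eq:saturation}
\mybox{If $u \in C_d$ satisfies $uC_{M-d} \subset \Der(C)g$, then $u \in \Der(C)g$.}
\end{equation}
There is nothing to prove if $M=d$, so we may assume that $q \geq 2$. By descending induction, it suffices to consider $v \in C_m$, where $d \leq m<M$, such that $x_av = D_ag$ for homogeneous derivations $D_a$. The derivation $x_bD_a - x_aD_b$ kills $g$ and has degree $m+2-d \leq q$. By \eqref{eq:derivations} it is zero. Since $C$ has depth at least two, for each $y \in C$ there is a unique $Dy \in C$ with $D_ay = x_a\,Dy$ for all $a$. This defines a derivation $D$ with $Dg = v$, and proves \eqref{eq:saturation}.

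\emph{Step 3: moving the equation.} Take the Jacobian matrix of the equations of $Z$ together with $g$. Each of its maximal minors has the form $Dg$, for a derivation $D$ of $C$ which does not depend on $g$. Also $g = Eg/d$. So there is a fixed space $\mathfrak d$ of derivations of degree $M-d$ such that, by \eqref{eq:minors} and \eqref{eq:same},
\[
\mathfrak d f = J_M = \mathfrak d f'.
\]
Set $f_t = (1-t)f+tf'$. Then $\mathfrak d f_t \subset J_M$ for all $t$. Let $T \subset \bC$ be the set of those $t$ for which equality holds and $f_t$ defines a smooth $n$-dimensional subscheme. It is Zariski open and contains $0$ and $1$.

Let $G$ be the algebraic group of graded automorphisms of $C$. Its Lie algebra $\mathfrak g$ consists of the derivations of degree zero. For $t \in T$ we have $(f'-f)C_{M-d} \subset J_M = \mathfrak d f_t$, so \eqref{eq:saturation} shows that $f'-f \in \mathfrak g f_t$. Moreover, $\dim \mathfrak g f_t = \dim \mathfrak g$ by \eqref{eq:derivations}.

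Mather's lemma \cite[Lemma 3.1]{Mat} says that a connected submanifold lies in a single orbit, if it is everywhere tangent to the orbits and those have constant dimension along it. We apply it to $\{f_t : t \in T\} \subset C_d$. It shows that $f' \in Gf$, and hence that $X \iso X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ci}(a)]
By \eqref{eq:serre}, any equivalence commutes with $\sO^i$. Apply Proposition \ref{th:main} with $q=i$.
\end{proof}

\subsection{Picard rank one}
For other Fano manifolds, the equations lie entirely within the range of Lemma \ref{th:estimate}. To see this, we use Green's $K_{p,1}$ theorem \cite[Theorem 3.c.1]{Gre}, in the following form. Let $X$ be a nondegenerate projective variety of dimension $n$ and codimension $c$, with $\Tor_{c-1}^R(A,\bC)_c \neq 0$. Then either $\deg X \leq c+2$, or $X$ lies on a variety of minimal degree of dimension $n+1$.

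\begin{lemma} \label{th:green}
Let $X$ be as in Theorem \ref{th:polarised}, and let $c$ be its codimension in the embedding by $\scrO(1)$. If $c \leq 2$, then $X$ is a complete intersection. If $c \geq 3$, its ideal is generated in degrees at most $n-i$.
\end{lemma}

\begin{proof}
Gorenstein ideals of codimension at most two are complete intersections. Suppose that $c \geq 3$, and set $\rho = n+1-i \geq 3$. The minimal resolution of $A$ over $R$ is self-dual, with last term $R(-c-\rho)$. Hence
\[
\Tor_1^R(A,\bC)_j \iso \big(\Tor_{c-1}^R(A,\bC)_{c+\rho-j}\big)^\vee.
\]
The right hand side vanishes for $j>\rho$, because the ideal contains no linear forms.

Suppose that it is nonzero for $j=\rho$. The $h$-vector of $A$ is $(1,c,\dots,c,1)$, with $\rho+1 \geq 4$ entries, so $\deg X \geq 2c+2$. By Green's theorem, $X$ lies on a variety of minimal degree of codimension at least two. That is a rational normal scroll or a cone over the Veronese surface, and is cut out by $2 \times 2$ minors of a matrix of linear forms. So there are $y_1,\dots,y_4 \in V$ such that $y_1y_2-y_3y_4$ is nonzero in $R$, but zero in $A$. Now $A$ is factorial, since $\scrO(1)$ generates the Picard group, and nonzero linear forms are irreducible in it. This is a contradiction.
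\end{proof}

\begin{proof}[Proof of Theorem \ref{th:polarised}]
By Lemma \ref{th:estimate}, the isomorphism between the algebras $\Gamma(\sO)$ identifies $V$ with $V'$. It also identifies the ideals of $X$ and $X'$ in all degrees up to $n-i$. In particular, the codimensions agree. If $c \geq 3$, Lemma \ref{th:green} shows that $X = X'$. If $c \leq 2$, apply Proposition \ref{th:main} with $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:prime}]
The dimensions of $X$ and $X'$ agree, by \eqref{eq:dimension}. Since $\sO \iso \sS^{-1}[n]$, any equivalence commutes with $\sO$. Apply Theorem \ref{th:polarised}.
\end{proof}

\section{The linear system of equations\label{sec:equations}}

In this section, $X$ is cut out by $k \geq 2$ equations $f_1,\dots,f_k$ of degree $d \geq 3$. Then $n-i = k(d-1)-1$. We write $P = \bP^{k-1}$, with coordinates $p_1,\dots,p_k$, and
\begin{equation}
\Lambda = \sO^{-d}[2].
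\end{equation}
The aim is to show that $\Lambda$ is intrinsic to $\Ku(X)$.

\subsection{Construction}
The sections $p_j$ of $\Lambda$ are the cohomological operators of commutative algebra \cite{Eis}. We need them in the following form.

\begin{lemma} \label{th:beta}
There is an exact functor $\beta$ from $D(P)$ to the homotopy category of endofunctors of $\Ku(X)$, such that $\beta(\scrO) \iso \id$, and $\beta(G(1)) \iso \Lambda\beta(G)$ naturally in $G$.
\end{lemma}

\begin{proof}
Let $D_{\mathit{sg}}$ be the quotient of the bounded derived category of finitely generated graded $A$-modules by the perfect complexes. Orlov's theorem \cite[Theorem 2.5]{Osg} says that $F \mapsto \bigoplus_{m \geq 1} R\Gamma(F(m))$ restricts to an equivalence from the left orthogonal of $\scrO(-i),\dots,\scrO(-1)$ to $D_{\mathit{sg}}$. By Serre duality, that orthogonal is $\Ku(X)$. On $\Ku(X)$, the functor agrees with $\Psi(F) = \bigoplus_{m \geq 0} R\Gamma(F(m))$. Since $\Psi(\scrO) = A$ is perfect, for $F \in \Ku(X)$ we have natural isomorphisms in $D_{\mathit{sg}}$,
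\[
\Psi(\sO F) \iso \Psi(F(1)) \iso \Psi(F)(1).
\]
So we may work in $D_{\mathit{sg}}$, where $\sO$ becomes the shift of internal grading.

Let $K$ be the Koszul dg algebra over $R$, with generators $\xi_j$ satisfying $d\xi_j = f_j$. It is quasi-isomorphic to $A$. We have $K \otimes_R K = K \otimes W$, where $W$ is the exterior algebra on the cycles $\xi_j \otimes 1 - 1 \otimes \xi_j$. These have cohomological degree $-1$ and internal degree $d$.

For a finite-dimensional graded dg $W$-module $N$, the product $K \otimes N$ is thus a $K$-bimodule. It is perfect on each side, so it acts on $D_{\mathit{sg}}$. The module $N = \bC(-ad)[2a]$ acts as $\Lambda^a$. The module $N = W$ acts as $K \otimes_R -$, which is zero on $D_{\mathit{sg}}$ because $R$ is regular.

Finally, consider the thick subcategory of the derived category of $W$ generated by the $\bC(ad)$, and divide it by that generated by the $W(ad)$. By Koszul duality \cite{BGG}, the quotient is $D(P)$, with $\bC(-ad)[2a]$ corresponding to $\scrO(a)$. The functor $N \mapsto K \otimes N$ descends to the required $\beta$.
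\end{proof}

\begin{lemma} \label{th:complete}
For $a \geq 0$, the map $H^0(P,\scrO(a)) \to \Hom^0(\id,\Lambda^a)$ given by $\beta$ is bijective, and $\Hom^s(\id,\Lambda^a) = 0$ for $s<0$.
\end{lemma}

\begin{proof}
The case $a=0$ is part of Lemma \ref{th:estimate}. Next, let $1 \leq j \leq k-1$ and $s \leq j$. Since $(k-j)(d-1)>1$, we have $s-2j \leq -j < \min(0,n-i-jd)$. So Lemma \ref{th:estimate} gives
\begin{equation} \label{eq:vanish}
\Hom^s(\id,\Lambda^{-j}) = \Hom^{s-2j}(\id,\sO^{jd}) = 0.
\end{equation}
By Beilinson's resolution \cite{Bei}, the cone of $H^0(\scrO(a)) \otimes \scrO \to \scrO(a)$ is an iterated extension of objects $\scrO(-j)[j]$ with $1 \leq j \leq k-1$. By \eqref{eq:vanish}, its image under $\beta$ receives no natural transformations of degree $\leq 0$ from the identity. This reduces the statement to the case $a=0$.
\end{proof}

\subsection{Extracting a root}
A power of $\Lambda$ is a shifted power of the Serre functor. The next result says that its sections determine $\Lambda$ itself.

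\begin{prop} \label{th:root}
Let $X$ and $X'$ be as above, with the same $(n,k,d)$. Then any equivalence $\Ku(X) \to \Ku(X')$ commutes with $\Lambda$.
\end{prop}

\begin{proof}
Use the equivalence to identify the two categories. We then have two functors $\Lambda,\Lambda'$, and correspondingly $\beta,\beta'$. By \eqref{eq:serre},
\[
\Lambda^i \iso \sS^d[2i-nd] \iso (\Lambda')^i.
\]
By Lemma \ref{th:complete}, both $\Gamma(\Lambda^i)$ and $\Gamma((\Lambda')^i)$ are the $i$-th Veronese subring of $\bC[p_1,\dots,p_k]$. Any graded automorphism of that subring comes from a linear change of coordinates. After such a change, $\beta$ and $\beta'$ therefore agree on the line bundles $\scrO(ai)$, $a \in \bZ$, and on the maps between them.

For $m \geq k$, choose an exact sequence of sheaves on $P$,
\[
0 \to G \to F_m \to \cdots \to F_0 \to \scrO(1) \to 0,
\]
where $F_j$ is a sum of copies of $\scrO(-a_ji)$ and $a_0<a_1<\cdots$. Since $\Ext^{m+1}(\scrO(1),G) = 0$, the complex $F_\bullet$ is isomorphic to $\scrO(1) \oplus G[m]$ in $D(P)$.

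The objects $\beta(F_\bullet)$ and $\beta'(F_\bullet)$ are convolutions of the same complex of functors $\beta(F_m) \to \cdots \to \beta(F_0)$. By Lemma \ref{th:complete}, there are no maps of negative degree from $\beta(F_j)$ to $\beta(F_l)$ for $j>l$. Under that condition, convolutions are unique up to isomorphism \cite[Lemma 1.5]{OK3}. Hence
\begin{equation} \label{eq:summands}
\Lambda \oplus \beta(G)[m] \iso \Lambda' \oplus \beta'(G)[m].
\end{equation}

By Beilinson's resolution again, every coherent sheaf on $P$ is an iterated extension of objects $\scrO(-j)[s]$ with $0 \leq j<k$ and $|s|<k$. The finitely many spaces $\Hom^*(\Lambda,(\Lambda')^{-j})$ and $\Hom^*(\Lambda',\Lambda^{-j})$ are finite-dimensional. So if $m$ is large enough, whatever $G$ is,
\[
\Hom^0(\Lambda,\beta'(G)[m]) = 0, \qquad \Hom^0(\Lambda',\beta(G)[m]) = 0.
\]
The isomorphism \eqref{eq:summands} and its inverse are then both triangular. Their components $\Lambda \to \Lambda'$ and $\Lambda' \to \Lambda$ are therefore mutually inverse.
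\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ci}(b)]
By \eqref{eq:serre} and Proposition \ref{th:root}, the equivalence commutes with $\sO^i$ and $\sO^d$. So it commutes with $\sO^q$, where $q = \gcd(i,d)$. Proposition \ref{th:main} applies as soon as
\[
2q \leq n-i = k(d-1)-1.
\]
If $q \leq d/2$, this holds for all $k \geq 2$ and $d \geq 3$. If $q=d$, it holds unless $k=2$ or $k=d=3$.
\end{proof}

\section{An example\label{sec:example}}

Consider a prime Fano threefold of genus four, $X = \{g=f=0\} \subset \bP^5$, where $g$ is a quadric and $f$ a cubic. Here $\sO = \sS^{-1}[3]$, so the whole algebra $\Gamma(\sO)$ is intrinsic to $\Ku(X)$.

By Lemma \ref{th:estimate}, the anticanonical linear system $\Hom^3(\sS,\id)$ is the six-dimensional space $V$ of linear forms. Its elements satisfy exactly one quadratic relation, which is $g$. Degree three lies just outside the range of that lemma. By \eqref{eq:minors}, the cubic relations are spanned by $gV$, by $f$, and by the fifteen minors
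\[
\partial_a g\, \partial_b f - \partial_b g\, \partial_a f.
\]
In particular, the injectivity range in Lemma \ref{th:estimate} is sharp.

If $g$ is nondegenerate, the minors span $\mathfrak{so}(g)f$. The cubic relations thus do not single out $f$. Modulo $g$, they form the tangent space to its orbit under the linear automorphisms of the quadric cone. Step 3 in the proof of Proposition \ref{th:main} shows that this tangent space determines the orbit, and hence $X$. That argument also covers the threefolds for which $g$ is degenerate.

\end{document}
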